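\documentclass[a4paper,11pt,twoside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\spec}{Spec}
\newcommand{\iso}{\cong}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mor}[1]{\xrightarrow{#1}}
\newcommand{\K}{\Bbbk}
\newcommand{\cat}[1]{\mathbf{#1}}
\newcommand{\fun}[1]{\mathsf{#1}}
\newcommand{\T}{\cat{T}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\Dsg}{\mathrm{D}_{\mathrm{sg}}}
\newcommand{\Dp}{\cat{Perf}}
\newcommand{\Coh}{\cat{Coh}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kf}{\mathcal{F}}
\newcommand{\kj}{\mathcal{J}}
\newcommand{\m}{\mathfrak{m}}
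\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}

\title{Inequivalent triangulations on a suspended category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an additive category with a fixed suspension can carry infinitely many pairwise inequivalent triangulations, all of them algebraic. The examples are singularity categories of plane curves, and over any field they depend on arbitrarily many parameters. We also determine all the pre-triangulations on the perfect and on the bounded derived category of an integral scheme which is projective over a noetherian ring, and we show that each of them satisfies the octahedral axiom.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about triangulated categories is how much information is stored in the distinguished triangles. Recall that a \emph{suspended category} is an additive category $\T$ with an autoequivalence $\Sigma$. Two triangulations $\Delta$ and $\Delta'$ on $(\T,\Sigma)$ are \emph{equivalent} if there is an exact equivalence $(\T,\Sigma,\Delta)\to(\T,\Sigma,\Delta')$. The problem, which as far as we know is due to Keller (see Balmer's note \cite{Ba}), reads as follows.
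\begin{quote}
\emph{Can a suspended category carry two inequivalent triangulations?}
\end{quote}

Different triangulations are easy to find. If $\T$ is linear over a ring and $\lambda$ is a unit of that ring, then
\begin{equation}\label{eqn:rescale}
\Delta_\lambda:=\{(f,g,\lambda h):(f,g,h)\in\Delta\}
\end{equation}
is a triangulation, usually distinct from $\Delta$ (see \cite{Ba}). But it is equivalent to $\Delta$, through the identity functor with a rescaled commutation with $\Sigma$. Heller \cite{He} parametrized all the \emph{pre-triangulations}, that is, the classes of triangles satisfying Verdier's axioms except possibly the octahedral one. His parameters were recently used to construct pre-triangulations which are not triangulations (see \cite{CILLSZ,DM1} and also \cite{DM2}). Igusa and Todorov \cite{IT} classified structures on the continuous cluster category, but in a topological setting and with varying suspension. In the direction of uniqueness, Muro \cite{Mu} treated idempotent complete Hom-finite categories with finitely many indecomposable objects over a perfect field. There the suspension determines an algebraic triangulation up to equivalence.

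\medskip

We answer the question by means of a very small family of hypersurfaces. Let $R$ be a principal ideal domain, let $p\in R$ be a prime element and put $q:=p^n$, with $n\geq1$. For $a\in R$ not divisible by $p$, consider the ring and its singularity category
\begin{equation}\label{eqn:Ta}
\Lambda_a:=R[x]/\big(x^2(ax-q)\big),\qquad
\T_a:=\Dsg(\Lambda_a)=\Db(\Lambda_a)/\Dp(\Lambda_a).
\end{equation}

\begin{thm}\label{thm:main1}
For fixed $R$ and $q$, the categories $\T_a$ are all equivalent as $R$-linear suspended categories. On the other hand:
\begin{itemize}
\item[(i)] If $R=\ZZ$, then $\T_a$ and $\T_b$ are equivalent as triangulated categories if and only if $a\equiv\pm b \pmod q$.
\item[(ii)] Let $R=\K[t]$, for a field $\K$, and let $q=t^n$ with $n\geq4$. Take
\[
a=1+t+a_2t^2+\dots+a_{n-2}t^{n-2},\qquad b=1+t+b_2t^2+\dots+b_{n-2}t^{n-2}.
\]
Then $\T_a$ and $\T_b$ are equivalent as triangulated categories if and only if some automorphism of $\K$ sends $a_j$ to $b_j$ for all $j$. A $\K$-linear exact equivalence exists if and only if $a=b$.
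\end{itemize}
\end{thm}

Thus $\Dsg(\ZZ[x]/(x^3-5x^2))$ carries a second algebraic triangulation, coming from the polynomial $2x^3-5x^2$, which is not equivalent to its own. Over a field $\K$ we obtain a single suspended category with a family of algebraic triangulations indexed by $\K^{n-3}$, no two of which are $\K$-linearly equivalent. For $\K=\RR$ this gives a continuum of classes, even if non-linear equivalences are allowed. We know of no earlier example of two inequivalent algebraic triangulations with the same suspension.

The theorem is proved in Sections \ref{sec:gluing} and \ref{sec:invariant}. The equivalences are obtained by gluing two localizations of $\T_a$ over the generic point of $\spec R$. This is a categorical form of Zabrodsky's mixing of homotopy types \cite{Za}.

\smallskip

The second result describes what happens for derived categories. Let $X$ be an integral scheme which is projective over a noetherian ring and is not the spectrum of a field. Then $R:=H^0(X,\ko_X)$ is a noetherian domain and $X$ is projective over $R$. Writing $X_K$ for the generic fibre of $X\to\spec R$, set
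\begin{equation}\label{eqn:Rtilde}
\widetilde R:=\begin{cases}
R&\text{if }\dim X_K>0,\\
\varprojlim_{0\neq r\in R}R/rR&\text{if }\dim X_K=0.
\end{cases}
\end{equation}
The second case contains all affine $X$, and the limit is the completion studied by Matlis \cite{Ma}.

\begin{thm}\label{thm:main2}
Let $\T$ be either $\Dp(X)$ or $\Db(X)$, with the usual shift. Then the group $\widetilde R^\times$ acts freely and transitively on the set of pre-triangulations of $\T$, and $R^\times$ acts as in \eqref{eqn:rescale}. Moreover, every pre-triangulation of $\T$ satisfies the octahedral axiom.
\end{thm}

The proof, in Section \ref{sec:derived}, combines Heller's theorem with an induction on cohomological amplitude. The latter adapts the way natural transformations are extended from an ample sequence by Orlov \cite[Prop.\ 2.16]{O1}, and from an almost ample set by Canonaco and Stellari \cite[Sect.\ 3]{CS}.

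\medskip

\noindent{\bf Motivations.} Passing from a dg category to its homotopy category is known to lose information (see, for example, \cite{Sc,RSV}). Theorem \ref{thm:main1} shows that forgetting the triangles is a further loss, already for categories of geometric origin. The nilpotents in $\Lambda_a$ are not responsible for this. Indeed, for $\K=\CC$, Kn\"orrer periodicity \cite[Thm.\ 2.1]{O2} identifies $\T_a$ with the singularity category of the normal threefold
\[
zw=x^2(a(t)x-t^n).
\]
What we do use is that the singularities are not isolated. In particular, our examples are not Hom-finite.

Theorem \ref{thm:main2} says that nothing of this kind occurs on a projective variety of positive dimension, however singular it is: the only triangulations are those in \eqref{eqn:rescale}. The same holds for an arithmetic surface, which has exactly two triangulations when $R=\ZZ$. By contrast, the triangulations of $\Dp(\ZZ)$ correspond to the units of $\widehat\ZZ$. The extra freedom has the same source in both theorems. When a category is semisimple at the generic point, its triangles can be rescaled along a closed subset without being changed elsewhere.

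\medskip

\noindent{\bf The plan of the paper.} Section \ref{sec:prel} contains some computations in $\T_a$ and a review of Heller's theory. In Section \ref{sec:gluing} we identify the suspended categories $\T_a$ with each other, and in Section \ref{sec:invariant} we tell their triangulations apart. Section \ref{sec:derived} is independent of these two and is devoted to Theorem \ref{thm:main2}.

\medskip

\noindent{\bf Notation.} Categories are additive and essentially small, and functors are additive. A \emph{graded functor} between suspended categories is a functor $\fun{F}$ with an isomorphism $\xi\colon\fun{F}\Sigma\to\Sigma\fun{F}$. Suspended categories are equivalent if there is a graded equivalence between them, and a triangulation can be transported along such an equivalence. A triangulation is \emph{algebraic} if it comes from the stable category of a Frobenius category. We write $\Db$ for the bounded derived category of finitely generated modules or of coherent sheaves.

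The fraction field of a domain $R$ is denoted by $K$. If $\T$ is $R$-linear and $R'$ is a localization of $R$, then $\T\otimes R'$ has the objects of $\T$ and the morphism groups $\Hom(A,B)\otimes_RR'$. An object $A$ is \emph{killed} by $r\in R$ if $r\cdot\id_A=0$.

\section{Preliminaries}\label{sec:prel}

We first collect what is needed about the categories $\T_a$. We then recall how pre-triangulations are parametrized, which will be used only in Section \ref{sec:derived}.

\subsection{The singularity categories}\label{subsec:sing}

We keep the notation of \eqref{eqn:Ta} and put $S:=R[x]$ and $y:=ax-q$. The ring $\Lambda_a=S/(x^2y)$ is Gorenstein of dimension one. By \cite[Thm.\ 4.4.1]{Bu}, $\T_a$ is the stable category of maximal Cohen--Macaulay $\Lambda_a$-modules, and so it is algebraic. Its morphism groups are therefore finitely generated $\Lambda_a$-modules, and they commute with localization. As bounded complexes of finitely generated modules extend from any localization, we have
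\begin{equation}\label{eqn:loc}
\T_a\otimes R'\simeq\Dsg(\Lambda_a\otimes_RR')
\end{equation}
for every localization $R'$ of $R$.

Since $a$ and $q$ are coprime, $S/(y)\iso R[1/a]$ is regular. Hence $\Lambda_a[1/x]$ is regular, and each morphism group of $\T_a$ is annihilated by a power of $x$. In particular, it is finitely generated over $R$.

Two objects will play a special role, namely
\[
L:=S/(x),\qquad C:=S/(x^2).
\]
Multiplication by $x$ and the projection form a short exact sequence, which gives a distinguished triangle
\begin{equation}\label{eqn:basic}
L\mor{i}C\mor{\pi}L\mor{v}\Sigma L.
\end{equation}

\begin{lem}\label{lem:homs}
The following hold in $\T_a$.
\begin{itemize}
\item[(i)] $\Sigma L\iso S/(xy)$, $\End(L)=R$, and $\Hom(L,\Sigma L)$ is the free $R$-module on $v$.
\item[(ii)] $\End(C)=R/(q^2)$, and the endomorphism $i\pi$ is the class of $q/a$.
\item[(iii)] The annihilator of $i$ in $R$ is $(q)$.
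\end{itemize}
\end{lem}

\begin{proof}
For a factorization $x^2y=gh$ we have an exact sequence
\[
0\to S/(g)\mor{h}\Lambda_a\to S/(h)\to0.
\]
Thus $\Sigma(S/(g))\iso S/(h)$, and the stable endomorphism ring of $S/(g)$ is $S/(g,h)$. The free resolution of $L$ has differentials $x$ and $xy$ alternately, and both vanish after applying $\Hom(-,L)$. So $\Ext^1_{\Lambda_a}(L,L)=R$, and the extension $C$ corresponds to the cocycle $1$. This proves (i).

For (ii), the ideal $(x^2,y)$ contains $q^2$, and $a$ is invertible modulo $q^2$. Hence $S/(x^2,y)=R/(q^2)$, with $x=q/a$. Clearly $i\pi$ is multiplication by $x$.

Finally, $\Hom_{\Lambda_a}(L,C)$ is the free $R$-module on $i$. The maps $L\to\Lambda_a$ are generated by multiplication by $xy$, which equals $-qx$ in $C$. This gives (iii).
\end{proof}

From now on we write $R_1:=R_{(p)}$ and $R_2:=R[1/p]$. Notice that
\begin{equation}\label{eqn:units}
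K^\times=R_1^\times\cdot R_2^\times.
\end{equation}

\begin{lem}\label{lem:away}
There is an $R_2$-linear exact equivalence $\T_a\otimes R_2\simeq\Dsg(R_2[x]/(x^2))$ sending $L$ to $R_2[x]/(x)$. In this category $\Sigma L\iso L$, and every object is a finite direct sum of copies of $L$ and of cones of morphisms $r\colon L\to L$, with $r\in R$ prime to $p$.

In particular, $\T_a\otimes K$ is equivalent to the category of finite dimensional $K$-vector spaces, with $L$ of dimension one.
\end{lem}

\begin{proof}
Once $q$ is inverted, $(x^2)$ and $(y)$ are comaximal. So $\Lambda_a\otimes R_2$ is the product of $R_2[x]/(x^2)$ and a regular ring, and the first claim follows from \eqref{eqn:loc}. Over $R_2[x]/(x^2)$ the module $L$ is its own syzygy.

A maximal Cohen--Macaulay $R_2[x]/(x^2)$-module $M$ is free over $R_2$. It is an extension of $xM$ by $\ker(x\colon M\to M)$, and both are direct sums of copies of $L$. Hence $M$ is the cone of a matrix with entries in $\End(L)=R_2$, and it remains to put this matrix in Smith normal form.
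\end{proof}

\subsection{Heller's parameters}\label{subsec:heller}

Let $(\T,\Sigma)$ be an idempotent complete suspended category admitting a pre-triangulation, with $\Sigma$ an automorphism. An unbounded complex $U=(U^j,d^j)$ in $\T$ is \emph{exact} if $\Hom(W,U)$ and $\Hom(U,W)$ are exact for all $W\in\T$. We denote by $\cat{K}(\T)$ the homotopy category of exact complexes. We write $U\sh{1}$ for the complex with terms $U^{j+1}$ and differentials $d^{j+1}$, with no change of sign.

\begin{lem}\label{lem:comparison}
Let $U$ and $V$ be exact complexes and let $j\in\ZZ$.
\begin{itemize}
\item[(i)] Any pair $(u^j,u^{j+1})$ with $d_V^ju^j=u^{j+1}d_U^j$ extends to a chain map $u\colon U\to V$.
\item[(ii)] A chain map $u$ is null-homotopic if and only if $d_V^ju^j\in d_V^j\,\Hom(U^{j+1},V^j)\,d_U^j$.
\end{itemize}
\end{lem}

\begin{proof}
In (i), one extends to the right by the exactness of $\Hom(U,-)$ and to the left by that of $\Hom(-,V)$. In (ii) the condition is clearly necessary. Conversely, if $du^j=dsd$, then $d(u^j-sd)=0$ and $(u^{j+1}-ds)d=0$. Exactness provides the two components of a homotopy next to $s$, and one continues in both directions.
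\end{proof}

The \emph{helix} of a triangle $\theta=(f,g,h)$ is the sequence $U(\theta)$ with $(d^0,d^1,d^2)=(f,g,h)$ and $d^{j+3}=\Sigma d^j$. Thus $U(\theta)\sh{3}=\Sigma U(\theta)$.

Fix a pre-triangulation $\Delta$. The helices of its triangles are exact. By Lemma \ref{lem:comparison} and (TR3), every object of $\cat{K}(\T)$ is isomorphic to such a helix, and every morphism between two of them is represented by a morphism of triangles. So there is a unique natural isomorphism $\tau_U\colon U\sh{3}\to\Sigma U$ on $\cat{K}(\T)$ which is the identity on these helices. We call it the \emph{parameter} of $\Delta$.

\begin{thm}\label{thm:heller} {\bf (\cite{He}, Theorem 16.4.)}
Taking the parameter is a bijection from the set of pre-triangulations of $(\T,\Sigma)$ onto the set of natural isomorphisms $\tau_U\colon U\sh{3}\to\Sigma U$ such that $\tau_{U\sh{1}}=-\tau_U\sh{1}$. A triangle belongs to the pre-triangulation with parameter $\tau$ if and only if its helix is an exact complex on which $\tau$ is the identity.
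\end{thm}

Heller works with the stable category of finitely presented functors on $\T$. It is equivalent to $\cat{K}(\T)$, by sending $U$ to the image of $\Hom(-,d^0)$. See \cite{GKO} for another account, and \cite{DM2} for one in terms of complexes.

\begin{definition}
The \emph{stable centre} $Z(\T)$ is the ring of natural endomorphisms $\eps$ of the identity of $\cat{K}(\T)$ such that $\eps_{U\sh{1}}=\eps_U\sh{1}$ for all $U$.
\end{definition}

By Theorem \ref{thm:heller}, the group $Z(\T)^\times$ acts freely and transitively on the pre-triangulations.

\begin{ex}\label{ex:scalar}
Let $\lambda$ be an invertible scalar. There is an isomorphism $U(f,g,\lambda h)\to U(f,g,h)$ given by $\lambda^{-k}$ in degrees $3k$, $3k+1$ and $3k+2$. It follows that the parameter of $\Delta_\lambda$ is $\lambda\tau$.
\end{ex}

The stable centre can be studied one morphism at a time. For $f\colon A\to B$, set
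\[
Q(f):=\Hom(A,B)\big/f\,\Hom(B,A)\,f,
\]
and write $\equiv$ for equality in $Q(f)$. Given $\eps\in Z(\T)$, choose an exact complex $U$ with $d^0=f$ and a chain map $(e^j)$ representing $\eps_U$. We put $\eps(f):=fe^0=e^1f$.

\begin{lem}\label{lem:calculus}
The class of $\eps(f)$ in $Q(f)$ does not depend on the choices, and it is zero if and only if $\eps_U=0$. If $f'\colon A'\to B'$ is another morphism and $\beta f=f'\alpha$, then
\begin{equation}\label{eqn:nat}
\beta\,\eps(f)-\eps(f')\,\alpha\in f'\,\Hom(B,A')\,f,
\end{equation}
for any representatives of the two classes.
\end{lem}

\begin{proof}
Extend $(\alpha,\beta)$ to a chain map $u\colon U\to U'$. As $u\eps_U=\eps_{U'}u$ in $\cat{K}(\T)$, Lemma \ref{lem:comparison}(ii) gives \eqref{eqn:nat}. A change of representatives modifies the left hand side by an element of the right hand side. The case $\alpha=\id$, $\beta=\id$ shows the independence of the choices, and the vanishing criterion is again Lemma \ref{lem:comparison}(ii).
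\end{proof}

\section{Gluing graded equivalences}\label{sec:gluing}

Here we prove the first assertion of Theorem \ref{thm:main1}. The categories $\T_a$ and $\T_b$ admit exact equivalences over $R_1$ and over $R_2$. We will see that these can be glued, provided that exactness is given up.

\subsection{The patching lemma}

Let $\cat{P}_a$ be the category of triples $(M_1,M_2,\alpha)$, where $M_j\in\T_a\otimes R_j$ and $\alpha\colon M_1\to M_2$ is an isomorphism in $\T_a\otimes K$. Its morphisms are the pairs of morphisms which are compatible over $K$, and $\Sigma$ acts on each entry.

\begin{lem}\label{lem:patch}
The functor $\T_a\to\cat{P}_a$, $M\mapsto(M,M,\id)$, is a graded equivalence.
\end{lem}

\begin{proof}
The exact sequence $0\to R\to R_1\oplus R_2\to K\to0$ remains exact after tensoring with any $R$-module, because $K$ is flat. So the functor is fully faithful.

Let $(M_1,M_2,\alpha)$ be in $\cat{P}_a$. By \eqref{eqn:units}, multiplying $\alpha$ by an element of $K^\times$ does not change the isomorphism class of the triple. We may thus assume that $\alpha$ comes from a morphism of $\T_a$. Its cone $N$ vanishes over $K$.

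By Lemma \ref{lem:away}, $N$ is isomorphic over $R_2$ to an object $N_2\in\T_a$ which is a finite sum of cones of morphisms $r\colon L\to L$, with $r$ prime to $p$. Such a cone is killed by $r^2$, so $p$ acts invertibly on $N_2$. The groups $\Hom(N_2,-)$ and $\Hom(-,N_2)$ are then unchanged when $p$ is inverted, and therefore $N_2$ is a retract of $N$ in $\T_a$. As $\T_a$ is triangulated, we get $N\iso N_1\oplus N_2$, where $N_1$ vanishes over $R_2$ and $N_2$ vanishes over $R_1$.

Complete the composition $M_2\to N\to N_1$ to a distinguished triangle
\[
M\mor{\alpha_2}M_2\to N_1\to\Sigma M.
\]
By the octahedral axiom, $\alpha=\alpha_2\alpha_1$ for some $\alpha_1\colon M_1\to M$ with cone $N_2$. Now $\alpha_j$ is invertible over $R_j$, and $(\alpha_1,\alpha_2^{-1})$ is an isomorphism from $(M_1,M_2,\alpha)$ to $(M,M,\id)$.
\end{proof}

\subsection{The equivalence}

\begin{prop}\label{prop:graded}
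For all $a,b\in R$ prime to $p$, there is an $R$-linear graded equivalence $\T_a\to\T_b$.
\end{prop}

\begin{proof}
The substitution $x\mapsto(b/a)x$ turns $x^2(ax-q)$ into $(b/a)^2x^2(bx-q)$. It gives an isomorphism of $R_1$-algebras $\Lambda_a\otimes R_1\to\Lambda_b\otimes R_1$. By this and by Lemma \ref{lem:away}, we have $R_j$-linear exact equivalences
\[
(\fun{E}_j,\xi_j)\colon\T_a\otimes R_j\longrightarrow\T_b\otimes R_j,\qquad j=1,2.
\]

Over $K$ they become $K$-linear equivalences between categories of finite dimensional vector spaces. So there is an isomorphism of functors $\eta\colon\fun{E}_1\to\fun{E}_2$ over $K$. For the same reason, the two isomorphisms $\Sigma\eta\circ\xi_1$ and $\xi_2\circ\eta\Sigma$ from $\fun{E}_1\Sigma$ to $\Sigma\fun{E}_2$ differ by an element of $K^\times$. In view of \eqref{eqn:units}, after multiplying each $\xi_j$ by a suitable unit of $R_j$, we have
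\begin{equation}\label{eqn:compat}
\Sigma\eta\circ\xi_1=\xi_2\circ\eta\Sigma.
\end{equation}
The new pairs $(\fun{E}_j,\xi_j)$ are graded equivalences, although they need not be exact.

The formula
\[
\fun{E}(M_1,M_2,\alpha):=\big(\fun{E}_1(M_1),\ \fun{E}_2(M_2),\ \eta_{M_2}\circ\fun{E}_1(\alpha)\big)
\]
defines an equivalence $\cat{P}_a\to\cat{P}_b$. By \eqref{eqn:compat}, the pair $(\xi_1,\xi_2)$ is an isomorphism $\fun{E}\Sigma\to\Sigma\fun{E}$. We conclude by Lemma \ref{lem:patch}.
\end{proof}

\section{Distinguishing the triangulations}\label{sec:invariant}

By Lemma \ref{lem:homs}, the element $q/a$ can be read off from the triangle \eqref{eqn:basic}. To make it an invariant, we have to show that an exact equivalence cannot move this triangle in any essential way. No linearity is assumed on the equivalences in this section.

\subsection{A characterization of $L$}

\begin{lem}\label{lem:L}
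Let $M\in\T_b$ be such that $\End(M)$ is isomorphic to $R$ as an abstract ring and $\Hom(M,\Sigma M)$ is a free right $\End(M)$-module of rank one. Then $M\iso L$ or $M\iso\Sigma L$.
\end{lem}

\begin{proof}
The finite $R$-algebra $\End(M)$ is a domain and not a field. Hence the structure map $R\to\End(M)$ is injective, and $\End(M)$ is torsion free over $R$. By Lemma \ref{lem:away}, $\End(M)\otimes K$ is a matrix algebra over $K$. Being commutative, it equals $K$. Since $R$ is integrally closed, we obtain isomorphisms of $R$-modules
\begin{equation}\label{eqn:free}
\End(M)\iso R\iso\Hom(M,\Sigma M).
\end{equation}
Using Lemma \ref{lem:away} once more, we see that $M\iso L\iso\Sigma L$ over $R_2$.

Now we work over $R_1$. Let $\m:=(p,x)\subset S$ and $y:=bx-q$. Every morphism group of $\T_b\otimes R_1$ is a module over one of the local rings $R_1[x]/(x^k)$. So localizing further at $\m$ is fully faithful. By \cite[Sect.\ 6]{Ei}, $M_\m$ is represented by a matrix factorization of $x^2y$ over $S_\m$ with all entries in $\m$. Let $l\geq1$ be its size.

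The endomorphisms of this factorization form a $2$-periodic complex $E$ of free $S_\m$-modules, and both its cohomology groups are isomorphic to $R_1$ by \eqref{eqn:free}. Thus $H^0(E/pE)$ has dimension one over $\kappa:=R/(p)$. But $E/pE$ is the endomorphism complex of a factorization of $bx^3$ over the discrete valuation ring $\kappa[x]_{(x)}$. By the Smith normal form, the latter is a direct sum of $l$ factorizations of size one. As all entries lie in $(x)$, the $l$ projections are linearly independent in $H^0(E/pE)$. It follows that $l=1$.

So $M_\m\iso S_\m/(g)$, for a proper divisor $g$ of $x^2y$. The elements $x$ and $y$ are non-associate primes of the regular local ring $S_\m$, whence we can take $g\in\{x,xy,x^2,y\}$. In the last two cases the endomorphism ring would be $R/(q^2)$, contradicting \eqref{eqn:free}. Therefore $M$ is isomorphic over $R_1$ to an object $L'\in\{L,\Sigma L\}$.

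We have shown that the image of $M$ in $\cat{P}_b$ is isomorphic to $(L',L',c)$, for some $c\in K^\times$. By \eqref{eqn:units} and Lemma \ref{lem:patch}, $M\iso L'$.
\end{proof}

\subsection{The invariant and the proof of Theorem \ref{thm:main1}}

\begin{prop}\label{prop:invariant}
Let $\fun{F}\colon\T_a\to\T_b$ be an exact equivalence. Then there are a ring automorphism $\gamma$ of $R$, a ring automorphism $\delta$ of $R/(q^2)$ and a unit $u\in R^\times$ such that
\begin{equation}\label{eqn:invariant}
u\cdot\delta(q/a)=q/b\qquad\text{and}\qquad\delta(r)\equiv\gamma(r)\pmod q\quad\text{for all }r\in R.
\end{equation}
If $\fun{F}$ is linear over a subring of $R$, then so is $\gamma$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:homs}(i), Lemma \ref{lem:L} applies to $\fun{F}(L)$. After composing $\fun{F}$ with a shift and replacing it by an isomorphic functor, we can assume that $\fun{F}(L)=L$. Let $\gamma$ be the induced automorphism of $\End(L)=R$.

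The image of \eqref{eqn:basic} is a distinguished triangle of $\T_b$
\[
L\mor{\fun{F}(i)}\fun{F}(C)\mor{\fun{F}(\pi)}L\mor{uv}\Sigma L.
\]
Here $u\in R^\times$, since the last morphism generates $\Hom(L,\Sigma L)$. We compare this with the triangle \eqref{eqn:basic} of $\T_b$, using the identity on the first term and $u$ on the third. By (TR3) there is an isomorphism $w\colon\fun{F}(C)\to C$ such that
\[
w\,\fun{F}(i)=i,\qquad\pi w=u\,\fun{F}(\pi).
\]
Define $\delta(e):=w\,\fun{F}(e)\,w^{-1}$, for $e\in\End(C)=R/(q^2)$. Then $u\,\delta(i\pi)=i\pi$, which is the first formula in \eqref{eqn:invariant} by Lemma \ref{lem:homs}(ii).

Finally, apply $\fun{F}$ to the identity $(r\cdot\id_C)\circ i=i\circ(r\cdot\id_L)$. This gives $\delta(r)\,i=\gamma(r)\,i$, and the second formula follows from Lemma \ref{lem:homs}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
The first assertion is Proposition \ref{prop:graded}.

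(i) For $R=\ZZ$ we necessarily have $\delta=\id$ and $u=\pm1$. So an exact equivalence forces $q/a=\pm q/b$ in $\ZZ/(q^2)$, that is, $a\equiv\pm b\pmod q$.

Conversely, $x\mapsto-x$ gives $\Lambda_a\iso\Lambda_{-a}$. If $b=a+cq$, the substitution $x\mapsto x/(1-cx)$ turns $x^2(ax-q)$ into $x^2(bx-q)/(1-cx)^3$. Thus
\[
\Lambda_a[(1+cx)^{-1}]\iso\Lambda_b[(1-cx)^{-1}].
\]
These localizations do not change the singularity categories, because $x$ acts nilpotently on every morphism group.

(ii) An automorphism of $\K$ as in the statement induces a ring isomorphism $\Lambda_a\iso\Lambda_b$. Conversely, given an exact equivalence, take $\gamma$, $\delta$ and $u\in\K^\times$ as in Proposition \ref{prop:invariant}. The automorphism $\gamma$ preserves $\K=R^\times\cup\{0\}$, and so $\gamma(t)$ has degree one. As $\delta(t)$ is nilpotent, \eqref{eqn:invariant} shows that $\gamma(t)=ct$ for some $c\in\K^\times$. Then $\delta(t)\equiv ct\pmod{t^n}$, which implies
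\[
\delta(t^n)\equiv c^nt^n\pmod{t^{2n-1}}.
\]
Substituting this in the first formula of \eqref{eqn:invariant} and dividing by $t^n$, we find
\[
\gamma(a)\equiv uc^n\,b\pmod{t^{n-1}}.
\]
The constant terms give $uc^n=1$, and the coefficients of $t$ then give $c=1$. The remaining coefficients give $\gamma(a_j)=b_j$ for $2\leq j\leq n-2$. If the equivalence is $\K$-linear, $\gamma$ is the identity on $\K$ and $a=b$.
\end{proof}

\section{Triangulations on derived categories}\label{sec:derived}

In this section $X$, $R$, $\widetilde R$ and $\T$ are as in Theorem \ref{thm:main2}, and $\ko_X(1)$ is an ample line bundle. The category $\T$ is idempotent complete. Its morphism groups are finitely generated over $R$ and commute with localization of $R$. Cones and distinguished triangles refer to the standard triangulation unless we say otherwise. Our main task is to compute $Z(\T)$.

\subsection{The criterion: reduction to sheaves}

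Let $\cat{S}\subseteq\T$ be a strictly full triangulated subcategory and put $\cat{E}:=\cat{S}\cap\Coh(X)$. We will assume the following.
\begin{itemize}
\item[$(\ast)$] \emph{If $A,B\in\cat{S}$ have no cohomology in positive degrees, there is a morphism $\rho\colon P\to B$ with $P\in\cat{E}$ such that $H^0(\rho)$ is surjective and $\rho\circ\Hom(A,P)=0$.}
\end{itemize}
This is a weak form of the existence of an almost ample set in the sense of \cite[Sect.\ 2.2]{CS}, where the group $\Hom(A,P)$ itself has to vanish.

\begin{prop}\label{prop:criterion}
Assume that $\cat{S}$ satisfies $(\ast)$ and let $\eps\in Z(\T)$.
\begin{itemize}
\item[(i)] There is a unique natural endomorphism $c$ of $\id_{\cat{E}}$ such that $\eps(f)\equiv c_Bf$ for every surjective morphism $f\colon A\to B$ in $\cat{E}$.
\item[(ii)] If $c=0$, then $\eps(f)\equiv0$ for every morphism $f$ in $\cat{S}$.
\end{itemize}
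\end{prop}

\begin{proof}
(i) Call a surjection $\rho\colon P\to A$ in $\cat{E}$ a \emph{cover} if $\rho\circ\Hom(A,P)=0$. Covers exist by $(\ast)$. For a cover we have $Q(\rho)=\Hom(P,A)$, and so $\eps(\rho)=c^\rho\rho$ for a unique $c^\rho\in\End(A)$. This proves the uniqueness of $c$.

Let $f\colon A\to B$ be a morphism in $\cat{E}$. Suppose that $\rho\colon P\to A$ and $\sigma\colon P'\to B$ are covers, that $f\rho$ factors through $\sigma$, and that $\sigma\circ\Hom(A,P')=0$. Then \eqref{eqn:nat} gives $fc^\rho\rho=c^\sigma f\rho$, whence
\begin{equation}\label{eqn:c}
fc^\rho=c^\sigma f.
\end{equation}

Observe that $\cat{E}$ contains the kernels of its surjections, and thus it is closed under fibre products along surjections. Applying $(\ast)$ to the fibre product of two covers of $A$, we find a cover which factors through both. So \eqref{eqn:c}, with $f=\id$, shows that $c_A:=c^\rho$ does not depend on $\rho$. For an arbitrary $f$, choose a surjection $\sigma\colon P'\to B$ with $\sigma\circ\Hom(A\oplus B,P')=0$, and then a cover $\rho$ factoring through $A\times_BP'$. Now \eqref{eqn:c} says that $c$ is natural.

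Finally, let $f$ be surjective and take a surjection $\rho\colon P\to A$ with $\rho\circ\Hom(B,P)=0$. Then $f\rho$ is a cover, and \eqref{eqn:nat} yields
\[
c_Bf\rho-\eps(f)\rho\in f\,\Hom(B,A)\,f\rho.
\]
Cancelling $\rho$, we get $\eps(f)\equiv c_Bf$.

\smallskip

(ii) Let $U$ be the helix of a distinguished triangle $A\mor{f}B\mor{g}D\to A[1]$ in $\cat{S}$. We must prove that $\eps_U=0$, and this property is invariant under rotating the triangle. Let $w$ be the number of elements of the smallest interval of integers containing all $j$ with $H^0(U^j)\neq0$. After a rotation, we can assume that $H^0(U^j)=0$ unless $3-w\leq j\leq2$. We argue by induction on $w$.

If $w\leq3$, then $A$, $B$ and $D$ are sheaves and $g$ is surjective. So $\eps(g)\equiv0$ by (i), and $\eps_U=0$ by Lemma \ref{lem:calculus}.

Let $w\geq4$. As $A$ and $B$ have no cohomology in positive degrees, we can take $\rho\colon P\to B$ as in $(\ast)$. Let $\beta\colon B\to B'$ be its cone. Complete $f':=\beta f$ to a distinguished triangle $A\to B'\to D'\to A[1]$, with helix $U'$. By the octahedral axiom, $D'$ is a cone of $g\rho$.

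Both $H^0(\rho)$ and $H^0(g\rho)$ are surjective, so $B'$ and $D'$ have no cohomology in degrees $\geq0$. In degrees $\leq-2$ they have the same cohomology as $B$ and $D$. Therefore
\[
H^0(U'^j)=0\quad\text{unless}\quad\min\{3-w,-2\}\leq j\leq0.
\]
This interval has $\max\{w-2,3\}<w$ elements, and by induction $\eps(f')\equiv0$.

By \eqref{eqn:nat}, there is then $s\colon B\to A$ such that $\beta\,(\eps(f)-fsf)=0$. Hence $\eps(f)-fsf$ lies in $\rho\circ\Hom(A,P)$, which is zero. Thus $\eps(f)\equiv0$, as required.
\end{proof}

\subsection{The stable centre}

We treat the two cases of \eqref{eqn:Rtilde} separately. In both we use the following standard fact. If $B\in\T$ has no cohomology in positive degrees and $m\gg0$, there is a morphism $\ko_X(-m)^{\oplus k}\to B$ which is surjective on $H^0$.

\begin{prop}\label{prop:positive}
If $\dim X_K>0$, the natural map $R\to Z(\T)$ is an isomorphism.
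\end{prop}

\begin{proof}
Since $X_K$ is integral and projective of positive dimension, the torsion free $R$-module $H^0(X,\ko_X(-m))$ vanishes for $m>0$. Writing a coherent sheaf $\kf$ as a quotient of a sum of powers of $\ko_X(1)$, we get $\Hom(\kf,\ko_X(-m))=0$ for $m\gg0$. If $A$ has no cohomology in positive degrees and $P$ is a sheaf, then $\Hom(A,P)=\Hom(H^0(A),P)$. So $\cat{S}=\T$ satisfies $(\ast)$.

By uniqueness, the endomorphism $c$ in Proposition \ref{prop:criterion} depends additively on $\eps$, and it is multiplication by $r$ when $\eps=r\in R$. Thus $\eps\mapsto c_{\ko_X}$ is a left inverse of the map in the statement.

Assume that $c_{\ko_X}=0$. For $m\gg0$ the sheaf $\ko_X(-m)$ embeds into $\ko_X$, so $c$ vanishes on it. Every object of $\cat{E}$ is a quotient of a sum of such sheaves. Hence $c=0$, and $\eps=0$ by Proposition \ref{prop:criterion}(ii) and Lemma \ref{lem:calculus}.
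\end{proof}

Assume now that $\dim X_K=0$. Then $X_K=\spec K$, the ring $R$ is not a field, and $\T\otimes K$ is equivalent to $\Db(K)$. So for every $f\colon A\to B$ in $\T$ there are $s\colon B\to A$ and $0\neq r\in R$ with $rf=fsf$. By Lemma \ref{lem:comparison}(ii), every object of $\cat{K}(\T)$ is killed by a non-zero element of $R$. The action of $R$ therefore extends to a ring homomorphism $\widetilde R\to Z(\T)$.

\begin{prop}\label{prop:zero}
If $\dim X_K=0$, the map $\widetilde R\to Z(\T)$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\cat{S}\subset\T$ be the triangulated subcategory of objects killed by some non-zero element of $R$. For $r\neq0$ write $\ko_r:=\ko_X/r\ko_X$. It is the cone of $r\colon\ko_X\to\ko_X$, and so it belongs to $\cat{E}$.

\smallskip

\noindent{\bf Step 1: $\cat{S}$ satisfies $(\ast)$.} Let $A$ and $B$ be as in $(\ast)$, both killed by $r\neq0$. Take a vector bundle $\kf$ with a morphism $\kf\to B$ which is surjective on $H^0$. It factors through $\kf/r\kf$, and we let $\rho$ be the composition
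\[
P:=\kf/r^2\kf\longrightarrow\kf/r\kf\longrightarrow B.
\]
A morphism $A\to P$ factors through $H^0(A)$, and hence through $r\kf/r^2\kf$. Its composition with $\rho$ is thus zero.

\smallskip

\noindent{\bf Step 2: the scalar.} Let $\eps\in Z(\T)$ and let $c$ be as in Proposition \ref{prop:criterion}. The elements $c_{\ko_r}\in H^0(X,\ko_r)$ are compatible with the projections $\ko_{rr'}\to\ko_r$. Consider the exact sequences
\[
0\to R/rR\to H^0(X,\ko_r)\to\{z\in H^1(X,\ko_X):rz=0\}.
\]
On the last term such a projection induces multiplication by $r'$. Choosing an $r'$ which annihilates the torsion of $H^1(X,\ko_X)$, we see that $c_{\ko_r}\in R/rR$. So $\eps\mapsto(c_{\ko_r})_r$ is an additive left inverse of $\widetilde R\to Z(\T)$. It remains to show that $\eps=0$ if $c_{\ko_r}=0$ for all $r$.

For $m\gg0$ we can identify $\ko_X(-m)$ with an ideal sheaf $\kj$. As $\ko_X/\kj$ vanishes on $X_K$, we have $r'\ko_X\subseteq\kj$ for some $r'\neq0$. Then $\kj/r\kj$ is a quotient of the subsheaf $\kj/rr'\ko_X$ of $\ko_{rr'}$. All these sheaves lie in $\cat{E}$, and so $c$ vanishes on $\kj/r\kj$. Every object of $\cat{E}$ is a quotient of a sum of sheaves of this form. Hence $c=0$ and, by Proposition \ref{prop:criterion}(ii), $\eps(f)\equiv0$ for all $f$ in $\cat{S}$.

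\smallskip

\noindent{\bf Step 3: arbitrary morphisms.} Let $f\colon A\to B$ be in $\T$. Choose $r\neq0$ annihilating the torsion submodules of $Q(f)$ and of $\Hom(B,A[1])$. For $k=1,2$, let $f_k\colon A_k\to B_k$ be the derived tensor product of $f$ with $\ko_{r^k}$. Denote by $\iota_k$ the natural maps $A\to A_k$ and $B\to B_k$.

Since $f_2$ is in $\cat{S}$, \eqref{eqn:nat} gives $\iota_2\,\eps(f)=f_2s_2f$ for some $s_2\colon B\to A_2$. Composing with the projection $\ko_{r^2}\to\ko_r$, we get $\iota_1\,\eps(f)=f_1s_1f$, where $s_1\colon B\to A_1$ is the image of $s_2$.

The image of $s_1$ under the boundary map to $\Hom(B,A[1])$ is $r$ times that of $s_2$. The latter is a torsion element, so the former is zero. Thus $s_1=\iota_1s$ for some $s\colon B\to A$, and $\iota_1(\eps(f)-fsf)=0$. This means that $\eps(f)-fsf\in r\,\Hom(A,B)$.

So the class of $\eps(f)$ equals $rz$, for some $z\in Q(f)$. This class is a torsion element, because the helix on $f$ is killed in $\cat{K}(\T)$ by a non-zero element of $R$. Then $z$ is a torsion element too, and $rz=0$.
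\end{proof}

\subsection{The octahedral axiom and the proof of Theorem \ref{thm:main2}}

Propositions \ref{prop:positive} and \ref{prop:zero}, together with Theorem \ref{thm:heller} and Example \ref{ex:scalar}, prove the first part of Theorem \ref{thm:main2}. Let $\tau$ be the parameter of the standard triangulation. For $\lambda\in\widetilde R^\times$, we write $\Delta_\lambda$ for the pre-triangulation with parameter $\lambda\tau$. The following statement completes the proof.

\begin{prop}
For every $\lambda\in\widetilde R^\times$, the pre-triangulation $\Delta_\lambda$ satisfies the octahedral axiom.
\end{prop}

\begin{proof}
If $\lambda\in R^\times$, then $\Delta_\lambda$ is equivalent to the standard triangulation. So we can assume that $\dim X_K=0$.

We use Neeman's equivalent form of the axiom (see \cite{N1} and \cite[Sect.\ 1.3, Prop.\ 1.4.6]{N2}). Let $\theta=(f,g,h)$ and $\theta'=(f',g',h')$ be in $\Delta_\lambda$, and let $\beta f=f'\alpha$. We have to complete $(\alpha,\beta)$ to a morphism of triangles $(\alpha,\beta,\gamma)$ whose mapping cone is in $\Delta_\lambda$.

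Take a non-zero non-unit $r\in R$ killing $U(\theta)$ and $U(\theta')$ in $\cat{K}(\T)$. For any completion $\gamma$, the helix of the mapping cone is the cone of a chain map $U(\theta)\to U(\theta')$. So it is exact and is killed by $r^2$.

Put $R':=(1+r^2R)^{-1}R$ and choose $\ell\in R$ congruent to $\lambda$ modulo $r^2$. Then $\ell$ is a unit of $R'$. Let $\T'$ be the category of the same kind as $\T$ on $X\times_R\spec R'$. We claim that a triangle of $\T$ whose helix is exact and killed by $r^2$ lies in $\Delta_\lambda$ if and only if its image in $\T'$ lies in $\Delta_\ell$. Indeed, the helix is homotopy equivalent to that of a standard triangle, so it stays exact in $\T'$. On both sides the condition is then that $\ell\tau-\id$ vanishes on it. By Lemma \ref{lem:comparison}(ii), this is the vanishing of an element of a group $Q(-)$ which is annihilated by $r^2$. Localization at $1+r^2R$ is injective on such elements, and the claim follows.

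Now $\Delta_\ell$ is a triangulation of $\T'$, and it contains the images of $\theta$ and $\theta'$. So in $\T'$ there is a completion $\gamma'$ whose mapping cone lies in $\Delta_\ell$. The completions in $\T$ form a coset $\gamma_0+N$, where
\[
N:=\{\nu:\nu g=0,\ h'\nu=0\},
\]
and those in $\T'$ form the coset $\gamma_0+N\otimes R'$. As $R'/rR'=R/rR$, there is a completion $\gamma$ in $\T$ such that $\gamma-\gamma'=r\nu$ with $\nu\in N\otimes R'$.

Since $h'\nu=0$, we can write $\nu=g'\nu_1$. Since $\nu g=0$, we can also write $\nu=\nu_2h$. Moreover $rh=hsh$ for some $s$, by Lemma \ref{lem:comparison}(ii). Therefore
\[
\gamma-\gamma'=\nu_2hsh=g'\nu_1s\,h.
\]
This says that $(\alpha,\beta,\gamma)$ and $(\alpha,\beta,\gamma')$ are homotopic morphisms of triangles in $\T'$, with $g'\nu_1s$ as the only non-zero component of the homotopy. Their mapping cones are then isomorphic (see \cite[Sect.\ 1.3]{N2}). By the claim, the mapping cone of $(\alpha,\beta,\gamma)$ lies in $\Delta_\lambda$.
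\end{proof}

\end{document}
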